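\documentclass[oneside,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\DeclareMathOperator{\II}{I}
\DeclareMathOperator{\AHI}{AHI}
\DeclareMathOperator{\APS}{APS}
\DeclareMathOperator{\CKh}{CKh}
\DeclareMathOperator{\Kh}{Kh}
\DeclareMathOperator{\SiHI}{\Sigma HI}
\DeclareMathOperator{\pt}{pt}
\DeclareMathOperator{\id}{id}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\WW}{\mathsf{W}}
\newcommand{\XX}{\mathsf{X}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\bw}{\mathbf{w}}

\newtheorem{THE}{Theorem}[section]
\newtheorem{LE}[THE]{Lemma}
\newtheorem{PR}[THE]{Proposition}
\newtheorem{COR}[THE]{Corollary}
\theoremstyle{definition}
\newtheorem{DEF}[THE]{Definition}
\numberwithin{equation}{section}

\title{Instantons and Khovanov Homology in Thickened Surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

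\begin{document}

\begin{abstract}
We extend Xie's spectral sequence from annular Khovanov homology to annular instanton Floer homology to thickened oriented surfaces of arbitrary genus. It starts from the homology of the Asaeda--Przytycki--Sikora (APS) complex with some signs changed, and an example shows that the change of signs cannot be avoided. As an application, we prove that APS homology with $\Z/2$ coefficients detects whether a link can be isotoped off a given vertical annulus or disk. It follows that APS homology detects the unlink in every thickened oriented surface, and that it has rank $2$ exactly for simple closed curves. The last statement was conjectured by Xie and Zhang.
\end{abstract}

\maketitle

\section{Introduction}

Let $I=[-1,1]$ and let $\Sigma$ be a compact connected oriented surface. Asaeda, Przytycki and Sikora \cite{APS} extended Khovanov homology \cite{Kh} to links in $I\times\Sigma$. We call their invariant the \emph{APS homology}. For the disk, Kronheimer and Mrowka \cite{KM11} related it to singular instanton Floer homology by a spectral sequence and deduced that it detects the unknot. For the annulus, Xie \cite{Xie} constructed a graded spectral sequence converging to the annular instanton Floer homology $\AHI$. Xie and Zhang \cite{XZ19} used it to detect the annular unlinks and the braid closures.

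The torus was then treated by Xie and Zhang \cite{XZ25}, and the surfaces of genus zero by Li, Xie and Zhang \cite{LXZ23,LXZ25}. These papers use an instanton Floer homology $\SiHI(L)$ which is defined for every $\Sigma$ (Definition \ref{def}). It is graded by $H_1(\Sigma;\Z)$, as is APS homology, and it agrees with $\AHI$ for the annulus. Our first result compares the two theories on all the remaining surfaces.

\begin{THE}\label{main}
Suppose $\Sigma$ is neither a sphere nor a torus. Let $L\subset I\times\Sigma$ be a link and let $D$ be a diagram of its mirror image $\overline L$. By changing the signs of some matrix entries in the differential of the APS complex $\CKh(D)$, one can obtain a chain complex $\CKh'(D)$ with the following property. For each $h\in H_1(\Sigma;\Z)$ there is a spectral sequence which starts from the degree $h$ part of $H_*(\CKh'(D);\C)$ and converges to $\SiHI(L,h)$. In particular,
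\[
\dim_\C\SiHI(L,h)\le\dim_{\Z/2}\APS(L,h;\Z/2).
\]
If $\partial\Sigma\ne\emptyset$ and $D$ has a checkerboard coloring, then no sign needs to be changed, and the spectral sequence starts from $\APS(\overline L,h;\C)$.
\end{THE}

Every diagram on a planar surface has a checkerboard coloring, so for the annulus we recover the spectral sequence from annular Khovanov homology to $\AHI$. The literal generalization of Xie's theorem, with no change of signs, is false.

\begin{PR}\label{example}
There is a link $L$ with four crossings in the thickened once-punctured torus such that $\dim\APS(\overline L;\C)\le 8$ and $\dim\SiHI(L)=12$.
\end{PR}

The $H_1$-grading of APS homology is induced by a finer grading, whose degrees are integer combinations of isotopy classes of essential simple closed curves. We say that a curve \emph{occurs} in $\APS(L)$ if it has non-zero coefficient in some degree where $\APS(L;\Z/2)$ is non-zero.

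\begin{THE}\label{annulus}
Let $c\subset\Sigma$ be a simple closed curve or a properly embedded arc. A link $L\subset I\times\Sigma$ can be isotoped off $I\times c$ if and only if every curve occurring in $\APS(L)$ can be isotoped off $c$.
\end{THE}

This was known for the annulus \cite{Xie,XZ19} and for the torus \cite{XZ25}. The curve $c$ may be separating, in which case the $H_1$-grading does not see it. Theorem \ref{annulus} settles the following statement, which was raised in \cite{XZ25} and is Conjecture 1.1 of \cite{LXZ23}. The torus and genus zero cases are the main results of those two papers.

\begin{THE}\label{conj}
For every $\Sigma$ and every non-empty link $L\subset I\times\Sigma$ we have $\dim\APS(L;\Z/2)\ge2$. Equality holds if and only if $L$ is isotopic to a simple closed curve in $\{0\}\times\Sigma$.
\end{THE}

\begin{COR}\label{ball}
A link $L\subset I\times\Sigma$ lies in a ball if and only if no curve occurs in $\APS(L)$. If $L$ has $k$ components and $\APS(L;\Z/2)$ agrees, with all its gradings, with that of the $k$-component unlink, then $L$ is the unlink.
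\end{COR}

\begin{COR}\label{virtual}
Let $K\subset I\times\Sigma$ be a knot, with $\Sigma$ closed. The genus of $\Sigma$ equals the virtual genus of $K$ if and only if every essential simple closed curve has positive geometric intersection number with some curve occurring in $\APS(K)$.
\end{COR}

We do not compute the differentials of Kronheimer and Mrowka's spectral sequence that involve only essential circles. Instead we filter the first page by the quantum grading in which essential circles have degree zero. This grading, and the semisimplicity of the degree zero part of the cobordism category in characteristic zero, are taken from Queffelec and Wedrich \cite{QW}, who also consider a variant of APS homology that agrees with it modulo $2$. A second filtration on the first page was used in \cite{LXZ23}, and the removal of trivial circles follows Bar-Natan \cite{BN}. The description of the first page that we obtain remains valid when $I\times\Sigma$ is embedded in other three-manifolds. To prove Theorem \ref{annulus}, we build such a manifold out of $c$.

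One may also ask whether APS homology determines the minimal number of intersections of $L$ with $I\times c$ when that number is not zero. For the annulus this is the categorified wrapping number conjecture, whose decategorified form was disproved by Ren \cite{Ren}. We do not settle it.

Section \ref{sec2} recalls APS homology and contains the algebra we need. Section \ref{sec3} treats the instanton Floer homology groups. Theorem \ref{main} and Proposition \ref{example} are proved in Section \ref{sec4}, and the remaining results in Section \ref{sec5}. Instanton Floer homology has complex coefficients unless we say otherwise. Numbered results of \cite{Xie,XZ19,XZ25,LXZ23} refer to the arXiv versions.

\section{Khovanov Homology in Thickened Surfaces}\label{sec2}

\subsection{Definition}
A circle in $\Sigma$ is \emph{trivial} if it bounds a disk, and \emph{essential} otherwise. Let $\mathcal C$ be the set of isotopy classes of unoriented essential circles, and fix an orientation of each class. A diagram $D$ has a resolution $D_v$ for each vertex $v$ of its cube. Assign $V=\Z\{\bv_+,\bv_-\}$ to each trivial circle of $D_v$ and $W=\Z\{\bw_+,\bw_-\}$ to each essential one. The group $\CKh(D)$ is the sum over $v$ of the resulting tensor products.

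An edge from $v$ to $u=v+e_i$ is a saddle $S_{vu}$. If it involves three trivial circles, the edge map is Khovanov's product or coproduct. If it involves one trivial and two essential circles, the edge map is one of
\begin{gather*}
\bv_+\otimes\bw_\pm\mapsto\bw_\pm,\qquad \bw_\pm\mapsto\bv_-\otimes\bw_\pm,\\
\bw_\pm\otimes\bw_\mp\mapsto\bv_-,\qquad \bv_+\mapsto\bw_+\otimes\bw_-+\bw_-\otimes\bw_+,
\end{gather*}
where the generators not listed go to zero. In the remaining cases only essential circles are involved, and the edge map is zero. These include the saddles that turn one circle into one circle, since both circles are then non-separating. With the usual signs on the edges we obtain a complex, whose homology $\APS(L)$ is a link invariant \cite{APS}.

Give $\bv_\pm$ degree $0$, and give $\bw_\pm$ degree $\pm\gamma\in\Z\mathcal C$ on a circle of class $\gamma$. This grading is preserved by the differential and induces the $H_1$-grading.

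\begin{LE}\label{basic}
Let $\F$ be a field.
\begin{enumerate}
\item[(a)] The dimension of $\APS(L;\F)$ in a given degree is unchanged if we negate the coefficient of one class $\gamma$, or replace $L$ by $\overline L$.
\item[(b)] If $L$ has $k$ components, then $\dim\APS(L;\F)\ge2^k$.
\item[(c)] Suppose $L\subset I\times\Sigma'$ for a $\pi_1$-injective subsurface $\Sigma'\subset\Sigma$. Then the complexes for $\Sigma'$ and $\Sigma$ agree, and the curves that occur for $\Sigma$ are the images of those that occur for $\Sigma'$.
\end{enumerate}
\end{LE}
\begin{proof}
Exchanging $\bw_+$ and $\bw_-$ on all circles of class $\gamma$ is a chain map, and the complex of the mirror image is the dual complex. This gives (a).

For (b), let $|D_v|$ be the number of circles of $D_v$. Non-zero edge maps change it by one, so its parity is a grading, with Euler characteristic $\sum_v(-2)^{|D_v|}$. The three ways of joining four endpoints at a crossing give $r+1$, $r$ and $r$ closed curves for some $r$, and $(-2)^{r+1}+2(-2)^r=0$. By induction on the number of crossings the sum is $\pm2^k$.

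For (c), a circle is trivial in $\Sigma'$ exactly when it is trivial in $\Sigma$. By (a), the signs of the coefficients in a degree for $\Sigma'$ can be chosen so that nothing cancels in $\Sigma$.
\end{proof}

\subsection{A Temperley--Lieb category}
Until the end of Section \ref{sec4} we assume that $\Sigma$ is neither a sphere nor a torus. Fix $D$, and let $\mathcal C_D$ be the finite set of classes of essential circles in its resolutions. Using thin neighborhoods of geodesics, choose an annulus $N_\gamma$ for each $\gamma\in\mathcal C_D$, so that classes with geometric intersection number zero have disjoint annuli.

A \emph{weight} is a function $n:\mathcal C_D\to\Z_{\ge0}$ such that the annuli of the classes in its support are disjoint. We order weights pointwise and regard them as elements of $\Z\mathcal C$. Let $C_n$ be the multicurve with $n(\gamma)$ parallel circles in each $N_\gamma$.

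Let $\T$ be the $\Z$-linear category whose objects are the weights. A basis of the morphisms from $n$ to $n'$ consists of the collections of Temperley--Lieb diagrams from $n(\gamma)$ to $n'(\gamma)$ points, one for each $\gamma$. In a composition, each closed loop is replaced by the factor $2$. There is a functor $\WW$ from $\T$ to $\Z\mathcal C$-graded groups with $\WW(n)=\bigotimes_\gamma W^{\otimes n(\gamma)}$. A cap sends $\bw_\pm\otimes\bw_\mp$ to $1$ and $\bw_\pm\otimes\bw_\pm$ to $0$, and a cup sends $1$ to $\bw_+\otimes\bw_-+\bw_-\otimes\bw_+$. The functor $\WW$ is faithful, because the vectors it assigns to distinct crossingless matchings have distinct leading terms in the lexicographic order.

Let $n(v)$ be the weight of the essential part of $D_v$, and let $\epsilon$ run over the labelings of the trivial circles of $D_v$ by signs. Then $\CKh(D)=\bigoplus_{v,\epsilon}\WW(n(v))$. Up to the sign of the edge, each non-zero component of the differential is the image under $\WW$ of an identity, a cap or a cup. Since $\WW$ is faithful, these morphisms define a complex $\XX(D)=\bigoplus_{v,\epsilon}n(v)$ over $\T$ with $\WW(\XX(D))=\CKh(D)$.

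\begin{LE}\label{algebra}
Let $\Phi$ be a linear functor from $\T\otimes\F$ to finite-dimensional vector spaces over a field $\F$.
\begin{enumerate}
\item[(a)] If $\F=\C$, the numbers $\dim\Phi(n)$ determine $\Phi$ up to isomorphism.
\item[(b)] Let $\mathcal S$ be a set of weights which is closed under passing to smaller weights. Suppose that $\Phi(n)=0$ for $n\in\mathcal S$, and that $H_*(\CKh(D);\F)$ vanishes in degree $n$ for all weights $n\notin\mathcal S$. Then $\Phi(\XX(D))$ is acyclic.
\end{enumerate}
\end{LE}
\begin{proof}
The argument is the usual one for highest weights. Adjoin direct sums and summands to $\T\otimes\F$. Morphism spaces are finite-dimensional, so the Krull--Schmidt theorem holds.

The space $\WW(n)$ is a line in degree $n$, and for a weight $m$ it vanishes in degree $m$ unless $m\le n$. Thus exactly one summand $T_n$ in a decomposition of $n$ into indecomposables contributes to that line. An endomorphism of $n$ acts on the line by the coefficient of the identity diagram, and every other diagram factors through a smaller weight. Hence the identity of any other summand factors through a sum of smaller weights, and that summand is a summand of a smaller weight. By induction, $n$ is the sum of $T_n$ and of objects $T_m$ with $m<n$.

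(a) For loop value $2$ in characteristic zero all the Jones--Wenzl idempotents exist \cite{Wenzl}. So $\operatorname{Hom}(T_m,T_n)$ is $\C$ if $m=n$ and zero otherwise. Therefore $\Phi$ is determined by the numbers $\dim\Phi(T_n)$, and these are determined inductively by the numbers $\dim\Phi(n)$.

(b) Write $\XX(D)$ as a sum of indecomposables and cancel invertible components of the differential until none is left. This preserves the homotopy type. Let $n$ be maximal among the weights such that $T_n$ remains. After applying $\WW$, only the copies of $T_n$ contribute to degree $n$, each giving a line. A non-invertible endomorphism of $T_n$ is nilpotent, so it acts as zero on the line. Hence $H_*(\CKh(D);\F)$ is non-zero in degree $n$, and $n\in\mathcal S$. It follows that every remaining $T_m$ has $m\in\mathcal S$, and so $\Phi(T_m)=0$.
\end{proof}

\section{Instanton Floer Homology for Links in a Thickened Surface}\label{sec3}

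\subsection{Singular instanton Floer homology and excision}
We collect the results that will be used; see \cite[Section 2]{LXZ23} for a review. Let $J$ be a link in a closed oriented three-manifold $Y$, and let $\omega$ be a one-manifold with $\omega\cap J=\partial\omega$. A closed connected oriented surface $S$ is \emph{non-integral} if $S\cdot J$ is odd, or if $S$ misses $J$ and $S\cdot\omega$ is odd. When each component of $Y$ contains such a surface, the group $\II(Y,J,\omega)$ is defined \cite{KM11}.

This group carries commuting operators $\mu(\pt)$ and $\mu(\alpha)$ for $\alpha\in H_2(Y;\Z)$. The latter are denoted $\mu^{\mathrm{orb}}$ in \cite{Xie}; they are linear in $\alpha$ and defined over $\mathbb Q$. Up to isomorphism, the group with its operators depends on $\omega$ only through its class in $H_1(Y,J;\Z/2)$. Cobordism maps are defined over $\Z$ up to sign, and they intertwine the operators of homologous classes.

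Let $\II^{(2)}$ be the generalized eigenspace on which $\mu(\pt)$ has eigenvalue $2$ for every point. If $S$ has genus $g$ and meets $J$ in $n$ points, let $\II(Y,J,\omega|S)\subset\II^{(2)}$ be the generalized eigenspace of $\mu(S)$ for the eigenvalue $2g-2+n$. For a disconnected surface we impose this condition for each component.

\begin{PR}[{\cite[Corollary 7.2]{KM10}, \cite[Propositions 2.1 and 6.1]{XZ19}}]\label{adj}
Let $Y$ be connected and let $S$ be non-integral with $2g-2+n\ge0$. The eigenvalues of $\mu(S)$ on $\II^{(2)}$ are integers of absolute value at most $2g-2+n$. If $n=0$ and $g\ge2$, the whole generalized $(2g-2)$-eigenspace of $\mu(S)$ lies in $\II^{(2)}$. If a component of $J$ contains exactly one endpoint of $\omega$, then $\II=\II^{(2)}$.
\end{PR}

\begin{THE}[{\cite[Theorem 7.7 and Proposition 7.8]{KM10}, \cite[Section 6]{XZ19}}]\label{exc}
Suppose that $n=0$, $m$ is odd and $g\ge1$, or that $n\ge3$ is odd.
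\begin{enumerate}
\item[(a)] Let $S_1,S_2$ be disjoint surfaces of genus $g$, each meeting $J$ in $n$ points and the interior of $\omega$ in $m$ points. Cutting along them and regluing crosswise gives a cobordism which induces an isomorphism on $\II(\,\cdot\,|S_1\cup S_2)$.
\item[(b)] Let $S$ have genus $g$, let $P,P'\subset S$ be disjoint sets of $n$ and $m$ points, and let $b\subset S-P'$ be a one-manifold with $b\cap P=\partial b$. Then
\[
\II\big(S^1\times S,\;S^1\times P,\;(S^1\times P')\cup(\{\pt\}\times b)\,\big|\,S\big)\cong\C.
\]
\end{enumerate}
\end{THE}

For a connected surface $S$ transverse to $J$, put $x_J(S)=\max\{0,|S\cap J|-\chi(S)\}$, and extend $x_J$ additively over components. We call $S$ \emph{minimizing} if it minimizes $x_J$ in its homology class.

\begin{THE}[{\cite[Theorem 2.1]{XZ25}}]\label{nonvanish}
Suppose $Y$ is connected, $Y-J$ is irreducible and $\omega$ is closed. If $S$ is a connected minimizing surface and $|S\cdot J|$ is odd and at least $3$, then $\II(Y,J,\omega|S)\ne0$.
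\end{THE}

Finally, $\AHI(L)=\II(S^1\times S^2,L\cup\mathcal K_2,u)$, where $\mathcal K_2$ consists of two product circles and $u$ is an arc joining them. It is graded by the eigenvalues of $\mu(S^2)$. The empty link gives a line in degree $0$, and the core of the solid torus gives a line in each of the degrees $\pm1$ \cite[Section 4.1]{Xie}.

\subsection{Definition and basic properties}
If $\Sigma$ is closed, let $R=\Sigma$ and choose a point $p\in R$ outside the diagram and the annuli $N_\gamma$. Otherwise let $R=\Sigma\cup F$ be closed, with $F$ connected of genus at least $2$, and choose $p\in F$. Then $H_1(\Sigma)$ injects into $H_1(R)$. Regard $I$ as an arc in $S^1$ and fix $t_*\in S^1-I$.

\begin{DEF}[\cite{XZ25,LXZ23}]\label{def}
For a link $L\subset I\times R$, put
\[
\SiHI(L)=\II(S^1\times R,L,S^1\times\{p\}|R).
\]
For $h\in H_1(R;\Z)$, let $\SiHI(L,h)$ be the simultaneous generalized eigenspace on which $\mu(S^1\times a)$ has eigenvalue $h\cdot a$ for all $a\in H_1(R;\Z)$.
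\end{DEF}

Here the bundle data come from a single bundle on $S^1\times R$. Links and cobordisms may therefore be moved across $S^1\times\{p\}$; see \cite[Section 4.2]{KM11}. The next proposition follows from standard excision arguments.

\begin{PR}\label{curves}
\begin{enumerate}
\item[(a)] $\SiHI(\emptyset)$ is a line in degree $0$. If $L_1$ and $L_2$ lie in disjoint slabs of $I\times R$, then $\SiHI(L_1\cup L_2)\cong\SiHI(L_1)\otimes\SiHI(L_2)$ as graded spaces.
\item[(b)] If $N\subset R$ is an annulus with non-separating core $\gamma$ and $L\subset I\times N$, then $\SiHI(L)\cong\AHI(L)$. For a suitable orientation of $\gamma$, degree $k[\gamma]$ corresponds to degree $k$.
\item[(c)] For an essential circle $\gamma$, the space $\SiHI(\gamma)$ is the sum of a line in degree $[\gamma]$ and a line in degree $-[\gamma]$.
\end{enumerate}
The isomorphisms in (a) and (b) commute up to sign with the maps of cobordisms supported in the slabs and in $I\times N$ respectively.
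\end{PR}
\begin{proof}
For a closed one-manifold $b\subset R-\{p\}$, put $\omega_b=(S^1\times\{p\})\cup(\{t_*\}\times b)$. The space $P_b=\II(S^1\times R,\emptyset,\omega_b|R)$ is a line by Theorem \ref{exc}. A diffeomorphism of $R$ that fixes $p$ and acts as $-1$ on $H_1(R)$ preserves $[R]$ and the mod $2$ class of $\omega_b$. It negates every $[S^1\times a]$, so all the operators $\mu(S^1\times a)$ vanish on $P_b$.

Excision along two level surfaces now gives (a). In the same way, excision with $P_b$ gives a graded isomorphism
\begin{equation}\label{change}
\SiHI(L)\cong\II(S^1\times R,L,\omega_b|R).
\end{equation}
Suppose $a$ is a non-separating circle and $S^1\times a$ misses $L$. If $b$ meets $a$ once, this torus is non-integral. So Proposition \ref{adj} shows that
\begin{equation}\label{nil}
\mu(S^1\times a)\ \text{is nilpotent on}\ \SiHI(L).
\end{equation}

For (b), assume $p\notin N$ and let $b$ be a circle crossing $N$ once. Excision along the two tori $S^1\times\partial N$ turns $(S^1\times R,L,\omega_b)$ into
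\[
(S^1\times R,\emptyset,\omega_b)\sqcup(T^3,L,b'),
\]
where $b'$ is the circle obtained from $b\cap N$. It takes $\mu(R)$ to $\mu(R)+\mu(T^2)$, where $T^2=\gamma\times b'$ is the level torus in $T^3$. The products of $\gamma$ with circles in the classes $[S^1]$ and $[S^1]+[b']$ can be moved off $L$. They are non-integral tori whose difference is $\pm[T^2]$. Hence $\mu(T^2)$ is nilpotent on $\II^{(2)}$, and $\SiHI(L)\cong\II^{(2)}(T^3,L,b')$.

Next, excise along $S^1\times\gamma\subset T^3$ and the torus around one component of $\mathcal K_2$ in $(S^1\times S^2,\mathcal K_2,u)$. Match $\gamma$ with the product longitude and $S^1$ with the meridian. The result is $(S^1\times S^2,L\cup\mathcal K_2,u)$, so $\SiHI(L)\cong\AHI(L)$. This isomorphism takes $\mu(S^1\times b)$ to $\pm\mu(S^2)$. Together with \eqref{nil} for the circles disjoint from $N$, this identifies the gradings. Naturality holds because the excision cobordisms are products over the regions containing the links.

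Part (c) for non-separating $\gamma$ is a case of (b). If $\gamma$ is separating, then $\SiHI(\gamma)$ lies in degree $0$ by \eqref{nil}. Choose non-separating circles $a_1,a_2$ on the two sides of $\gamma$, and dual circles $b_1,b_2$ on the same sides. Apply \eqref{change} with $b=b_1\cup b_2$ and excise along $S^1\times a_1$ and $S^1\times a_2$. This replaces $R$ by a connected surface of the same genus in which $\gamma$ is non-separating. Hence the dimension is $2$.
\end{proof}

\subsection{Functoriality}
We will use two kinds of functors $G$ on links in $I\times\Sigma$.
\begin{enumerate}
\item[(A)] $G=\SiHI$, with its grading.
\item[(B)] Embed $I\times\Sigma$ in a closed connected oriented three-manifold $Y$. Outside $I\times\Sigma$, choose a link $L_0$ and an arc $\omega$ joining two distinct components of $L_0$. Fix $\alpha\in H_2(Y;\Z)$ and $e\in\Z$, and let $G(L)$ be the generalized $e$-eigenspace of $\mu(\alpha)$ on $\II(Y,L\cup L_0,\omega)$.
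\end{enumerate}
In both cases a link cobordism $S$ induces a map $G(S)$, defined up to sign and invariant under isotopy. The space $G(L)$ is defined over $\mathbb Q$. Its intersection with the image of the integral Floer homology is therefore a lattice $G_\Z(L)$ of full rank, and cobordism maps preserve these lattices. Adding a \emph{handle} to a surface means taking the connected sum with a small standard torus.

\begin{LE}\label{deloop}
Let $U$ be an unknot in a ball disjoint from $L$. For $j=0,1$, let $a_j:G(L)\to G(L\cup U)$ and $b_j:G(L\cup U)\to G(L)$ be induced by a standard disk with $j$ handles. Then $(a_0,a_1):G(L)^{\oplus2}\to G(L\cup U)$ is an isomorphism, and
\[
b_0a_0=b_1a_1=0,\qquad b_0a_1=\pm2\id,\qquad b_1a_0=\pm2\id.
\]
\end{LE}
\begin{proof}
For $G=\AHI$ and $L=\emptyset$ this is \cite[Proposition 5.9]{Xie}, which is taken from \cite[Section 8]{KM11}. In case (A), move the ball into a separate slab and apply Proposition \ref{curves}(a) and (b).

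In case (B), move the ball next to a component $K_1$ of $L_0$ that meets $\omega$. Excise $(Y,L\cup L_0,\omega)\sqcup(S^1\times S^2,U\cup\mathcal K_2,u)$ along the tori around $K_1$ and around one component of $\mathcal K_2$. The result is $(Y,L\cup U\cup L_0,\omega)\sqcup(S^1\times S^2,\mathcal K_2,u)$. Thus
\[
\II(Y,L\cup U\cup L_0,\omega)\cong\II(Y,L\cup L_0,\omega)\otimes\AHI(U),
\]
naturally for cobordisms in the ball. The four maps commute with $\mu(\alpha)$, so the statement passes to $G$.
\end{proof}

So a standard sphere contributes the factor $0$, and a standard sphere with one handle contributes $\pm2$. We also obtain the neck-cutting relation
\begin{equation}\label{neck}
2\id=\pm a_0b_1\pm a_1b_0\qquad\text{on } G(L\cup U).
\end{equation}

A basis morphism of $\T$ from $n$ to $n'$ factors as caps followed by cups. Taking the product of each diagram with the core of its annulus gives a \emph{standard cobordism} from $C_n$ to $C_{n'}$. The caps take place in the annuli of $n$, and then the cups in those of $n'$.

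\begin{LE}\label{functor}
\begin{enumerate}
\item[(a)] The standard cobordisms make $n\mapsto G_\Z(C_n)\otimes\Z/2$ a linear functor on $\T\otimes\Z/2$.
\item[(b)] In case (A), their signs can be chosen so that $n\mapsto G(C_n)$ is a linear functor on $\T\otimes\C$. It is isomorphic to $\WW\otimes\C$ as a functor to $H_1$-graded spaces.
\end{enumerate}
\end{LE}
\begin{proof}
When two standard cobordisms are composed, the cups of the first and the caps of the second all lie in the annuli of the middle weight. So the composite is isotopic to the standard cobordism of the composite diagram, together with a torus $\gamma\times S^1$ for each closed loop.

The torus of an innermost loop bounds a solid torus which misses the rest of the surface. Compressing along a meridian disk gives a standard sphere. After an isotopy, a neighborhood of that disk is a neck as in \eqref{neck}. Hence the torus contributes a factor $\frac12(\pm2\pm2)$, which is even. This proves (a).

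For (b), orient the parallel circles of $C_n$ alternately. The orientation of the first circle in $N_\gamma$ may be chosen by any rule that depends only on $\gamma$ and on $n$ modulo $2$. All standard cobordisms are then oriented, and they miss $S^1\times\{p\}$. The maps of such cobordisms have canonical signs, which are compatible with isotopy and composition (\cite[Section 4.4]{KM11}; see also \cite[Section 2.3]{LXZ23}).

With these signs, $b_0a_1=b_1a_0=\tau\id$ for a single number $\tau=\pm2$, since both composites are a standard oriented torus. Relation \eqref{neck} becomes $\tau\id=a_0b_1+a_1b_0$. So the torus of a loop contributes $(\tau+\tau)/\tau=2$, and we have a functor. The same computation for a standard torus shows that $\tau=2$.

By Proposition \ref{curves}(a) and (c), $G(C_n)$ and $\WW(n)\otimes\C$ have the same dimension in each degree $h$. Now apply Lemma \ref{algebra}(a) in each degree.
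\end{proof}

\section{The Spectral Sequence}\label{sec4}

Let $D$ be a diagram of $\overline L$, and let $G$ be a functor of kind (A) or (B).

\subsection{The cube of resolutions}
\begin{PR}\label{cube}
There is a spectral sequence converging to $G(L)$ with
\[
E_1=\bigoplus_vG(D_v),\qquad d_1=\sum_{u=v+e_i}\pm\,G(S_{vu}).
\]
In case (A) it is graded. If the $D_v$ and $S_{vu}$ are coherently oriented and the maps have their canonical signs, then the signs in $d_1$ make every face of the cube anticommute.
\end{PR}
\begin{proof}
For the whole Floer homology this is \cite[Corollaries 6.9 and 6.10]{KM11}. In \cite[Section 5.1]{Xie}, the operator of a surface is lifted to a filtered chain map of the cube, compatibly with its action on the Floer homology of $L$. That construction uses only that the surface misses small balls around the crossings, which we can always arrange.

So each operator $\mu(\alpha)$ acts on the spectral sequence. These actions commute on $E_1$, hence on every page. Taking simultaneous generalized eigenspaces is exact, and by Proposition \ref{adj} the operator $\mu(\pt)$ is not needed to define $G$.
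\end{proof}

\subsection{Differentials on the $E_1$-page}
Let $|v|$ be the sum of the coordinates of $v$. For a labeling $\epsilon$ of the trivial circles of $D_v$, put
\[
q(v,\epsilon)=|v|+\#\{\text{labels }+\}-\#\{\text{labels }-\}.
\]

\begin{PR}\label{leading}
There is a decomposition $E_1\cong\bigoplus_{v,\epsilon}G(C_{n(v)})$ in which $d_1$ does not decrease $q$. The part of $d_1$ that preserves $q$ is obtained from the differential of $\XX(D)$ by replacing each identity, cap or cup with the map of its standard cobordism, up to sign.
\end{PR}
\begin{proof}
Let $C_v$ be the essential part of $D_v$. Create the trivial circles of $D_v$ by disjoint disks in $[0,1]\times\Sigma$, and add a handle to the disk of each circle labeled $-$. Dividing the induced map by $2$ for each handle gives $\iota_\epsilon:G(C_v)\to G(D_v)$. Define $\pi_\epsilon:G(D_v)\to G(C_v)$ in the same way, capping off the trivial circles and adding a handle for each label $+$. Apply Lemma \ref{deloop} repeatedly, starting with the innermost circles. It shows that $\bigoplus_\epsilon\iota_\epsilon$ is an isomorphism, and that its inverse has components $\pm\pi_\epsilon$.

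Consider a matrix entry $\pi_{\epsilon'}G(S_{vu})\iota_\epsilon$. Let $P\subset[0,1]\times\Sigma$ be the cobordism from $C_v$ to $C_u$ formed by $S_{vu}$ and the disks, and let $d$ be the number of handles. The entry is $\pm2^{-d}$ times the map of $P$ with these handles added. If $D_v$ and $D_u$ have $k$ and $k'$ trivial circles, then $\chi(P)=k+k'-1$. Therefore
\[
q(u,\epsilon')-q(v,\epsilon)=2d-\chi(P).
\]

The closed components of $P$ are spheres. They bound balls in $[0,1]\times\Sigma$, so they can be evaluated and removed, innermost first. A sphere without a handle makes the entry zero. Every other component has essential boundary, so it is an annulus or has Euler characteristic $-1$. Hence a non-zero entry does not decrease $q$. It preserves $q$ only if each sphere has exactly one handle and each remaining component is an annulus without a handle. In that case the factors $\pm2$ of the spheres cancel $2^{-d}$.

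We compare this condition with Section \ref{sec2}. It forces $\epsilon=\epsilon'$ on the trivial circles away from the saddle, and it excludes the saddles that involve only essential circles. For a saddle with three trivial circles, it selects the non-zero coefficients of Khovanov's product and coproduct. For a saddle with one trivial circle, it requires the label $+$ if that circle is incoming and $-$ if it is outgoing. These are exactly the non-zero entries of $\XX(D)$.

It remains to identify the annuli. If the saddle involves one trivial circle, the union of its disk with the band of the saddle is either a disk attached to an essential circle along an arc, or an annulus between two adjacent parallel circles. So in each case the annuli of $P$ form the trace of an isotopy, possibly together with one cap or cup between adjacent parallel circles.

Choose an isotopy from $C_v$ to $C_{n(v)}$ for each $v$. Since $\Sigma$ is not a torus, the space of multicurves isotopic to $C_v$ is simply connected. Indeed, the identity component of the group of diffeomorphisms fixing $\partial\Sigma$ is contractible \cite{Gramain}, and it acts transitively on that space with connected stabilizer (see \cite[Section 3.6]{FM}). So the induced isomorphism $G(C_v)\cong G(C_{n(v)})$ is independent of the isotopy up to sign. For a given edge we may thus use isotopies that carry the annuli of $P$ to the standard cobordism. This completes the proof.
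\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Take $G=\SiHI$ and filter $(E_1,d_1)$ by $q$. By Proposition \ref{leading} and Lemma \ref{functor}(b), the associated graded complex is isomorphic, as an $H_1$-graded complex, to $\CKh(D)\otimes\C$ with the signs of some entries changed. These signs define $\CKh'(D)$.

The filtration gives a spectral sequence from $H_*(\CKh'(D);\C)$ to $E_2$. Following it by the later pages of Proposition \ref{cube} gives the required spectral sequence. Since $\CKh'(D)$ and $\CKh(D)$ agree modulo $2$, the inequality follows from the universal coefficient theorem and Lemma \ref{basic}(a).

Now suppose $\partial\Sigma\ne\emptyset$ and $D$ is checkerboard colored. Orient each $D_v$ as the boundary of its black regions. The colors along $\partial\Sigma$ do not depend on $v$, so the induced orientations of the $C_{n(v)}$ follow a rule of the type allowed in the proof of Lemma \ref{functor}(b). All the surfaces and isotopies in the proof of Proposition \ref{leading} are now oriented, and they stay away from $p\in F$. With canonical signs, a sphere with one handle contributes $+2$. So the only signs in the associated graded complex are the signs of the edges in Proposition \ref{cube}. Any two sign assignments that make all faces anticommute give isomorphic complexes.
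\end{proof}

For functors of kind (B) we obtain a vanishing result.

\begin{PR}\label{vanish}
Let $c\subset\Sigma$ be a simple closed curve, and suppose every curve occurring in $\APS(L)$ can be isotoped off $c$. If $G(C)=0$ for every multicurve $C\subset\Sigma-c$, then $G(L)=0$.
\end{PR}
\begin{proof}
Let $\mathcal S$ be the set of weights $n$ such that each curve in the support of $n$ can be isotoped off $c$. Then $C_n$ can be isotoped off $c$, so $G(C_n)=0$ for $n\in\mathcal S$. By Proposition \ref{leading}, the associated graded complex of $(E_1,d_1)$ is the complexification of a complex on $\bigoplus_{v,\epsilon}G_\Z(C_{n(v)})$. Its reduction modulo $2$ is the image of $\XX(D)$ under the functor of Lemma \ref{functor}(a). That reduction is acyclic by Lemmas \ref{basic}(a) and \ref{algebra}(b). Hence the complexification is acyclic, and $E_2=0$.
\end{proof}

\subsection{The signs are necessary}
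\begin{proof}[Proof of Proposition \ref{example}]
Let $\gamma$ and $\ell$ be circles meeting once in the once-punctured torus. Let $L'$ be the closure of the two-strand braid $\sigma_1^2$ in a neighborhood of $\ell$. Let $L$ be the union of $L'$ and a copy of $\gamma$ lying above it. By Proposition \ref{curves}, $\dim\SiHI(L)=2\dim\AHI(L')$.

The first page of Xie's spectral sequence for $L'$ is, up to duality,
\[
W\otimes W\longrightarrow V\oplus V\longrightarrow V\otimes V,
\]
with maps of ranks $1$ and $2$. The group at each vertex lies in a single homological degree modulo $2$, and all four edge maps are non-zero. The total differential has odd degree, so the first and last columns have the same parity and $d_2=0$. Thus $\dim\AHI(L')=6$ and $\dim\SiHI(L)=12$.

By Lemma \ref{basic}(a), it suffices to bound $\dim\APS(L;\C)$. Let $P$ and $P'$ be the complexes obtained by replacing $\sigma_1^2$ with the trivial braid and with the cap-cup tangle. Each is a square, indexed by the two crossings on $\gamma$. Then $\CKh(L)$ has the form $P\to P'\oplus P'\to P'\otimes V$. Cancelling one copy of $P'$ against $P'\otimes\bv_-$ leaves
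\[
P\xrightarrow{\ s\ }P'\xrightarrow{\ x-x'\ }P'.
\]
Here $s$ is the saddle, and $x$ and $x'$ act on the circles through the cap and the cup respectively. They act by $\bv_+\mapsto\bv_-\mapsto0$ on a trivial circle and by zero on an essential one.

Each vertex of $P$ is a single essential circle, so $\dim H_*(P)=8$. The complex $P'$ is
\[
W\longrightarrow(V\oplus V)\otimes W\longrightarrow W.
\]
Its first map is $\bw\mapsto(\bv_-,\bv_-)\otimes\bw$. Its second sends $(\bv_+,0)\otimes\bw$ to $\bw$ and $(0,\bv_+)\otimes\bw$ to $-\bw$, and kills the generators labeled $\bv_-$. So $H_*(P')=\C\{y_+,y_-\}\otimes W$, where
\[
y_+=[(\bv_+,\bv_+)],\qquad y_-=[(\bv_-,0)]=-[(0,\bv_-)].
\]

At each middle vertex of $P$, the saddle splits off the trivial circle of the corresponding vertex of $P'$. Hence $s_*$ maps onto $y_-\otimes W$. Of the two trivial circles at the middle vertices of $P'$, one contains the cap and the other contains the cup. So
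\[
(x-x')y_+=\pm[(\bv_-,-\bv_-)]=\pm2y_-.
\]
Both induced maps therefore have rank $2$, and $\dim\APS(L;\C)\le8+4+4-8=8$.
\end{proof}

\section{Applications of the Spectral Sequence}\label{sec5}

We will use two standard facts about $I\times\Sigma$ \cite[Section 3]{Wald}. An annulus with essential boundary is boundary parallel if both boundary circles lie on the same end. An essential annulus or a product disk running from one end to the other can be made vertical by an ambient isotopy.

We also use a theorem of Myers \cite[Theorem 1.1]{Myers}. In a compact connected oriented three-manifold with no boundary spheres, every link is homotopic to an \emph{excellent} link. The exterior of an excellent link is irreducible, and its incompressible tori and properly embedded incompressible annuli are boundary parallel.

\subsection{Closed surfaces}
\begin{PR}\label{closed}
Let $\Sigma$ be closed of genus $g\ge2$, let $c$ be an essential circle, and suppose $(I\times\Sigma)-L$ is irreducible. If every curve occurring in $\APS(L)$ can be isotoped off $c$, then $L$ can be isotoped off $I\times c$.
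\end{PR}
\begin{proof}
\emph{Step 1: the ambient manifold.} Let $H=[-1,2]\times\Sigma$. Each component of $\Sigma-c$ has positive genus. So there are finitely many essential circles in $\Sigma-c$ such that $c$ is, up to isotopy, the only essential circle having geometric intersection number zero with all of them. Place these circles at distinct levels of $(1,2)\times\Sigma$, and call the resulting link $\lambda$.

Put $A=[2,3]\times c$. If $c$ is non-separating, let $X=[2,3]\times\Sigma$. If $c$ is separating, obtain $X$ from $[2,3]\times\Sigma$ by removing a ball on each side of $A$ and gluing the two boundary spheres. Let $Y=H\cup X$, with level $3$ glued to level $-1$. Thus $Y$ is $S^1\times\Sigma$ or $(S^1\times\Sigma)\#(S^1\times S^2)$. It contains the torus $T=S^1\times c$, and $A$ and the components of $\partial H$ are $\pi_1$-injective in $Y$.

The manifold $X_0$ obtained by cutting $X$ along $A$ is connected, and its boundary components have genus at least $2$. Choose an excellent link $\Lambda\subset X_0$ whose components generate $H_1(X_0)$. Choose a knot $K\subset X-\Lambda$ that meets $A$ once, oriented so that $T\cdot K=1$.

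The exterior of $\Lambda$ in $X_0$ is irreducible. So is $H-L-\lambda$, because no component of $\lambda$ lies in a ball. Gluing along incompressible surfaces shows that
\[
Z=Y-\Lambda\qquad\text{and}\qquad Z'=Y-\Lambda-L-\lambda
\]
are irreducible.

Let $m=|L\cap T|$. By Lemma \ref{basic}(b), $\APS(L;\Z/2)$ is non-zero in some degree. That degree represents the mod $2$ homology class of $L$, so the hypothesis implies that $m$ is even. Fix an odd number $N>m+4$. Let $L_0$ consist of $\lambda$, of $N$ parallel copies of $K$, and of $N$ parallel copies of each component of $\Lambda$. We take $K$ and $\Lambda$ to be among the copies. Put $J=L\cup L_0$.

The manifold $Z'-K$ is irreducible, since $K$ is homologically non-trivial. It is not a solid torus, so the tori around $K$ and $\Lambda$ are incompressible in it. Hence adding the parallel copies keeps it irreducible, and $Y-J$ is irreducible. Moreover $T\cdot J$ is odd and at least $3$, and $x_J(T)=N+m$.

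\emph{Step 2: the class $[T]$ has a connected minimizing representative of positive genus.} Let $S$ be a minimizing representative, so that $x_J(S)\le N+m$. Some component $S_1$ has $S_1\cdot K\ne0$, and then $x_J(S_1)\ge N-2$. Every other component therefore meets $J$ in at most $m+4<N$ points. So it has algebraic intersection number zero with $K$ and with each component of $\Lambda$.

The group $H_1(Y)$ is generated by these curves and by one loop dual to $\Sigma$. Hence the other components are homologous to multiples of $[\Sigma]$, and $[S_1]=[T]+k[\Sigma]$ for some $k$.

The surface $S_1$ meets $J$ in at most $N+m+2$ points, and at least $N$ of them lie on the copies of $K$. So it misses at least one copy of each component of $\Lambda$. Thus $S_1$ is isotopic to a non-separating surface in $Z$. As $Z$ is irreducible, $S_1$ is not a sphere, and $x_J(S_1)\ge N$.

If $k=0$, then $S_1$ is the required surface. Otherwise some component $S_2$ is homologous to $\pm[\Sigma]$, because a connected non-separating surface represents a primitive class. If $c$ is non-separating this is impossible: $S_1$ and $S_2$ are disjoint, while the intersection product of their classes is $\pm[c]\ne0$ in $H_1(Y)$.

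Suppose $c$ is separating. There is a map $Y\to\Sigma$ of degree one on the level surfaces, so $S_2$ has genus at least $g$. Hence $x_J(S)\ge N+2g-2$. Let $\Sigma_1$ be a side of $c$ with genus $g_1\le g/2$. The connected surface $A\cup(\{-1,2\}\times\Sigma_1)$ has genus $2g_1$, is homologous to $T$, and meets $J$ in $N$ points. Its complexity $x_J$ is $N+4g_1-2\le N+2g-2$. So it is minimizing, and Step 2 is proved.

\emph{Step 3: this representative is a torus that misses $L$, $\lambda$ and $\Lambda$.} Call it $S$. Let $\omega$ be a short arc joining two copies of $K$, and let $\omega'\subset S$ be an arc joining the same two copies. Choose a closed one-manifold $\omega_0$ with $[\omega_0]+[\omega']=[\omega]$ in $H_1(Y,J;\Z/2)$.

By Theorem \ref{nonvanish}, $\II(Y,J,\omega_0|S)\ne0$. Excise along $S$ with the product of Theorem \ref{exc}(b), taking $b=\omega'$. This replaces $\omega_0$ by $\omega_0\cup\omega'$, so $\II(Y,J,\omega|S)\ne0$. In other words, $x_J(S)$ is an eigenvalue of $\mu(T)$ on $\II(Y,L\cup L_0,\omega)$.

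If $C\subset\Sigma-c$ is a multicurve, then $T$ meets $C\cup L_0$ in $N$ points. By Proposition \ref{adj}, $\mu(T)$ has no eigenvalue greater than $N$ on $\II(Y,C\cup L_0,\omega)$. Apply Proposition \ref{vanish} to the functors of kind (B) with $\alpha=[T]$ and $e>N$. It gives $x_J(S)\le N$. Since $S$ has positive genus and meets every copy of $K$, it is a torus and it meets $J$ nowhere else.

\emph{Step 4: finding the annulus.} The torus $S$ is non-separating in the irreducible manifolds $Z'$ and $Z$, so it is incompressible in both. Isotope it in $Z'$ so that it meets $\partial H$ only in circles that are essential in both surfaces. It does not lie in $H$, because $S\cdot K=1$. So $S\cap H$ is a union of annuli. We claim that one of them joins the two ends of $H$.

If not, all these annuli are boundary parallel in $H$, and $S$ is isotopic in $Z$ to a torus in $X-\Lambda$. Isotope this torus to meet $A$ minimally. If it meets $A$, it is cut into incompressible annuli in the exterior of $\Lambda$ in $X_0$. Their boundary circles are parallel to the cores of the two copies of $A$ in $\partial X_0$. These annuli are boundary parallel, since $\Lambda$ is excellent. No component of $\Sigma-c$ is an annulus, so each of them is parallel into one copy of $A$. This contradicts minimality.

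The torus therefore misses $A$, and it is boundary parallel in the exterior of $\Lambda$ in $X_0$. So it bounds a neighborhood of a component of $\Lambda$. This contradicts $S\cdot K=1$ and proves the claim.

The annulus we have found misses $L\cup\lambda$. An ambient isotopy of $H$ carries it to $[-1,2]\times c'$ for some essential circle $c'$. Each component of $\lambda$ is then homotopic into $\Sigma-c'$, so $c'$ is isotopic to $c$. The isotopy carries $L$ off $[-1,2]\times c'$, which completes the proof.
\end{proof}

\subsection{The general case}
\begin{proof}[Proof of Theorem \ref{annulus}]
If $L$ misses $I\times c$, it has a diagram in $\Sigma-c$, and all circles in its resolutions miss $c$. This proves one direction.

For the converse we may assume that $c$ is essential and not boundary parallel, since otherwise every link can be isotoped off $I\times c$. The torus case is \cite[Theorem 1.2]{XZ25}. Suppose a sublink $L''$ lies in a ball that misses the rest of $L$. Then $\APS(L)=\APS(L-L'')\otimes\Kh(L'')$ over $\Z/2$, and neither condition in the theorem changes when $L''$ is deleted. So we may assume that $(I\times\Sigma)-L$ is irreducible. If $\Sigma$ is closed, Proposition \ref{closed} now applies.

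Suppose $\partial\Sigma\ne\emptyset$, and let $R=\Sigma\cup F$ as in Section \ref{sec3}. Then $(I\times R)-L$ is irreducible. If $c$ is closed, put $\hat c=c$. If $c$ is an arc, let $\hat c$ be its union with an essential arc in $F$. In either case $\hat c$ is essential and in minimal position with $\partial\Sigma$. By Lemma \ref{basic}(c) and Proposition \ref{closed}, there is an annulus $E\subset(I\times R)-L$ with $\partial E=\partial I\times\hat c$. Make $E$ transverse to $I\times\partial\Sigma$, and use irreducibility to remove the inessential circles of intersection.

If $c$ is closed, an essential circle of intersection would make $c$ parallel to a component of $\partial\Sigma$. So $E$ lies in $I\times\Sigma$.

If $c$ is an arc, the intersection contains two arcs. Neither has both endpoints on one end of $I\times R$, for then a subarc of $\hat c$ would be homotopic relative to its endpoints into $\partial\Sigma$, contradicting minimal position. So both arcs span $E$, and there is no essential circle of intersection. Thus $E\cap(I\times\Sigma)$ is a product disk.

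In both cases $E\cap(I\times\Sigma)$ misses $L$, and an ambient isotopy of $I\times\Sigma$ carries it to $I\times c$.
\end{proof}

\subsection{Detection results}
\begin{proof}[Proof of Theorem \ref{conj}]
The inequality follows from Lemma \ref{basic}(b), and a simple closed curve has rank $2$ by definition. Suppose $\dim\APS(L;\Z/2)=2$. We use induction on the genus of $\Sigma$. Genus zero is \cite[Theorem 1.2]{LXZ23}.

By Lemma \ref{basic}(a), a degree involving $r$ distinct curves gives $2^r$ degrees in which the homology is non-zero. So at most one curve $\gamma$ occurs in $\APS(L)$. If the genus is positive, there is a non-separating circle $c$ disjoint from $\gamma$. By Theorem \ref{annulus} we may isotope $L$ into $I\times\Sigma'$, where $\Sigma'$ is $\Sigma$ cut along $c$. By Lemma \ref{basic}(c), the APS homology of $L$ in $I\times\Sigma'$ still has rank $2$. As $\Sigma'$ has smaller genus, $L$ is isotopic to a simple closed curve.
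\end{proof}

\begin{proof}[Proof of Corollary \ref{ball}]
A link in a ball has a diagram in a disk, so no curve occurs. Conversely, suppose no curve occurs. Unless $\Sigma$ is a disk or a sphere, it contains a non-separating circle (if it is closed) or a non-separating arc (if it is not). By Theorem \ref{annulus} we may cut along it, which lowers the first Betti number. By Lemma \ref{basic}(c), still no curve occurs. So we arrive at a disk or a sphere, and $L$ lies in a ball. Then $\APS(L;\Z/2)=\Kh(L;\Z/2)$ with its homological and quantum gradings, and the latter detects the unlink \cite{BS,HN}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{virtual}]
By Kuperberg's theorem \cite{Kup}, the genus of $\Sigma$ exceeds the virtual genus of $K$ exactly when $K$ can be isotoped off $I\times c$ for some essential circle $c$. Now apply Theorem \ref{annulus}.
\end{proof}

\end{document}
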